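\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Vbar}{\overline{V}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\unr}{\operatorname{unr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Explicit reduction over unramified fields]{Explicit reduction modulo $p$ in slope less than $1$ over unramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

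\begin{abstract}
Let $p>2$ and let $K\neq\Qp$ be a finite unramified extension of $\Qp$. We determine the semisimplified reductions of the $2$-dimensional crystalline representations of $G_K$ of slope between $0$ and $1$, for arbitrary labelled weights and an arbitrary Hodge filtration. This extends a theorem of Buzzard and Gee from $\Qp$ to all unramified fields. In place of the $p$-adic local Langlands correspondence we use expansions of periods as Hahn series.
\end{abstract}
\maketitle

\section{Introduction}

For $p>2$, Buzzard and Gee \cite{BG09,BG13} computed the reductions of the crystalline representations $V_{k,a}$ of $G_{\Qp}$ with $0<v(a)<1$. The answer depends only on $k$ modulo $p-1$, with one exception. If $k>3$, $k\equiv3\pmod{p-1}$ and $\tau=\frac{(k-2)p-a^2}{ap(k-3)}$ is integral, then the reduction is a twist of an unramified representation on which Frobenius has trace $\overline\tau$. Here we solve the same problem over every other unramified extension of $\Qp$, with no genericity condition or bound on the weights. The Hodge filtration now has moduli, and the answer depends on them.

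Let $p$ be odd, let $f\geq2$, put $q=p^f$, and let $K/\Qp$ be unramified of degree $f$. Normalise the valuation $v$ of $\Qpbar$ by $v(p)=1$, and label the embeddings $\iota_i:K\to\Qpbar$, $i\in\Z/f$, so that $\iota_i\circ\varphi=\iota_{i-1}$. Fix integers $h_i\geq0$, $i\in\Z/f$, with $\sum h_i\geq2$ (smaller weights are covered by Fontaine--Laffaille theory). Fix $\alpha\in\Qpbar$ with
\[0<s:=v(\alpha)<1.\]
Call a sequence $(x_k)$ \emph{quasi-periodic} if $x_{k+f}=\alpha^{-2}x_k$. Let $(x_i)_{i\in\Z}$ be such a sequence in $\Qpbar$, with $h_ix_i\neq0$ for some $i$. Let $D=\bigoplus_{i\in\Z/f}D_i$ be the filtered $\varphi$-module with weights $\{0,h_i\}$ in which $D_i$ has basis $e_i,e_i'$, where $e_{i+f}=\alpha e_i$, $e'_{i+f}=\alpha^{-1}e_i'$, and
\[\varphi(e_{i-1})=e_i,\qquad\varphi(e'_{i-1})=p^{h_i}e_i',\qquad
\Fil^{h_i}D_i=\langle e_i'+x_ie_i\rangle\ \text{ if }h_i>0.\]
It is weakly admissible and irreducible. Put $V=V^*_{\mathrm{cris}}(D)$, and write $\Vbar$ for the semisimplified reduction of $V$. Up to unramified twist, this gives every crystalline representation of these weights for which $\varphi^f$ has an eigenvalue of valuation $s$.

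The recipe for $\Vbar$ has three steps.

\emph{Exponents.} Put $H=\sum_{i=1}^fh_ip^{f-i}$. There are unique $a_i\in\{1,\dots,p\}$, $i\in\Z/f$, not all equal to $1$, with $\sum_{i=1}^fa_ip^{f-i}\equiv H\pmod{q-1}$. Set
\[\gamma_i=\sum_{n\geq1}a_{i+n}p^{-n},\qquad m_i=\sum_{n\geq1}h_{i+n}p^{-n}-\gamma_i,\qquad N_i=m_i+h_i=pm_{i-1}+a_i.\]
Then $\frac1{p-1}<\gamma_i\leq\frac p{p-1}$, and $m_i$ is an integer with $m_i\geq-1$. Define
\[I=\Z\cup\{i-\tfrac12:a_i>1=a_{i+1}\},\qquad\delta_i=\gamma_i/p^i,\qquad\delta_{i-1/2}=(\gamma_i+1)/p^i.\]
Write $k^-$ and $k^+$ for the predecessor and successor of $k$ in $I$. Say that $c\in I$ is \emph{close} if $2\delta_{c^+}>\delta_c$. In that case $2\delta_{c^+}-\delta_c=\delta_{c^*}$ for a unique $c^*\in I$ (Lemma~\ref{close}).

\emph{Coordinates.} Let $\varphi(u)=u^p$ and $\lambda_i=\prod_{n\geq0}(1+u^{p^n}/p)^{h_{i-n}}$. Let $\mathcal N_i$ be the space of polynomials of degree at most $N_i$ having no term $u^n$ with $p\mid n$ and $n<N_i$. By Lemma~\ref{normal} there are unique quasi-periodic sequences of polynomials $b_i\in\mathcal N_i$ and of functions $X_i$ on the open unit disc such that
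\begin{equation}\label{defb}
p^{h_i}X_i=\varphi(X_{i-1})+\varphi(\lambda_{i-1})b_i,\qquad X_i\equiv x_i\pmod{(u+p)^{h_i}}.
\end{equation}
This is a linear system of size $\sum h_i$ for the $b_i$. Expand $b_i/(u+p)^{h_i}=\sum_{j\geq0}g_{i,j}u^{m_i-j}$, and define $(y_k)_{k\in I}$ by
\[y_i=g_{i,0}+g_{i+1,a_{i+1}},\qquad y_{i-1/2}=g_{i,1}.\]

\emph{Pivots.} A \emph{pivot system} for $(y_k)$ consists of a quasi-periodic sequence $(z_k)_{k\in I}$ in $\Qpbar$ and rational numbers $(T_k)_{k\in I}$ with $T_{k+f}=T_k-s$, subject to the following rules, in which $S=\{k:T_k<T_{k^-}\}$:
\begin{equation}\label{rules}
T_k=\min\bigl(T_{k^-},\,v(z_k)-T_{k^-}\bigr),\qquad
z_k=\begin{cases}y_k-y_{c^+}^2/z_c&\text{if }k=c^*,\ c\in S\text{ close},\\ y_k&\text{otherwise.}\end{cases}
\end{equation}
It is \emph{strict} if $v(z_k)\neq2T_{k^-}$ for all $k$. Given a pivot system, choose $\varpi_k$ of valuation $T_k$, with $\varpi_{k+f}=\alpha^{-1}\varpi_k$, and with $\varpi_k=\varpi_{k^-}$ for $k\notin S$. Let $\zeta_k\in\Fpbar$ be the reduction of $z_k/(\varpi_k\varpi_{k^-})$, and put
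\[A_k=\begin{pmatrix}0&\zeta_ku^{-\delta_k}\\-\zeta_k^{-1}u^{\delta_k}&0\end{pmatrix}\ \ (k\in S),\qquad
A_k=\begin{pmatrix}1&\zeta_ku^{-\delta_k}\\0&1\end{pmatrix}\ \ (k\notin S).\]
Let $P(u)=A_f\cdots A_{0^+}$ and $Q=\diag(u^{\delta_0},1)P(u^q)\diag(u^{-q\delta_0},1)$. The entries of $Q$ are Laurent polynomials, so
\[\mathbb V(Q)=\{w\in(\F_q((u))^{\mathrm{sep}}\otimes_{\F_q,\iota_0}\Fpbar)^2:\ w=Q\varphi^f(w)\}\]
is a $2$-dimensional representation of $G_\infty=G_{K((-p)^{1/p^\infty})}\cong G_{\F_q((u))}$. Recall that a semisimple mod $p$ representation of $G_K$ is determined by its restriction to $G_\infty$.

The following theorem combines Lemma~\ref{exist} and Corollary~\ref{main}. The characters in it are defined in \S\ref{notation}.

\begin{ithm}\label{A}
A pivot system for $(y_k)$ exists, and for any such system $\Vbar|_{G_\infty}\cong\mathbb V(Q)^{\mathrm{ss}}$. Suppose that the system is strict, as can be arranged whenever no index is close. Write $S\cap(0,f]=\{k_1<\dots<k_n\}$ and $d=q(\delta_{k_1}-\delta_{k_2}+\dots\pm\delta_{k_n})$.
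\begin{enumerate}
\item If $n$ is odd, then $\Vbar\cong\ind(\omega_2^{(q-1)d})$.
\item If $n$ is even, then $\Vbar\cong\omega^d\unr(\overline\mu)\oplus\omega^{H-d}\unr(\overline\mu^{-1})$, where
\[\mu=(-1)^{n/2}\,\alpha\,\frac{z_{k_2}z_{k_4}\cdots z_{k_n}}{z_{k_1}z_{k_3}\cdots z_{k_{n-1}}}.\]
\end{enumerate}
\end{ithm}

In parallel weight there is no need to solve \eqref{defb} (Corollary~\ref{parallel}).

\begin{ithm}\label{B}
Suppose that $h_i=h\geq2$ for all $i$, and take $a\in\{2,\dots,p\}$ with $a\equiv h\pmod{p-1}$. Then $I=\Z$, $\delta_i=ap^{-i}/(p-1)$, no index is close, and formulae \textup{(1)} and \textup{(2)} of Theorem~\ref{A} hold for any strict pivot system for the sequence $(x_i)$ itself.
\end{ithm}

Thus in parallel weight $\Vbar$ depends on $h$ only modulo $p-1$, with no exceptional class. For example, if $f=2$ and $\mu=-\alpha x_2/x_1$, then $\Vbar$ is
\[\ind(\omega_2^{(p+1)a}),\qquad\omega^a\unr(\overline\mu)\oplus\omega^{pa}\unr(\overline\mu^{-1}),\qquad\text{or}\qquad\ind(\omega_2^{p(p+1)a}),\]
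according as $v(\mu)$ is negative, zero or positive.

The phenomenon found in \cite{BG13} reappears in non-parallel weight, through the close indices. Suppose that $f=2$, $(a_1,a_2)=(1,p)$, $y_1\neq0$, and $\tau=-\alpha y_2/y_1$ is integral. Then \eqref{rules} becomes the equation $\mu+\mu^{-1}=\tau$, and $\omega^{-p}\otimes\Vbar$ is unramified with Frobenius trace $\overline\tau$ (Corollary~\ref{discs}).

Over $\Qp$ the method of \cite{BG09,BG13} has been carried to larger slopes (see for instance \cite{BhG15,BGR18,GR19,BGV26}) and to $p=2$ \cite{BV26}. It depends on the $p$-adic local Langlands correspondence, which is not available over $K$. The closest work to ours is that of Ghate and Pandey \cite{GP26}. They study the reductions of the corresponding representations of $\mathrm{GL}_2(K)$ for slopes in $(0,1)$, but do not compute Galois representations. Their exceptional weights are those for which an index is exceptional in the sense of \S\ref{comb}. On the Galois side, Dousmanis \cite{Dou10} and Guzman \cite{Guz24a,Guz24b} treat families over $K$ in which certain parameters have large valuation compared with the weights, or in which the weights are small. We do not treat ramified fields or $p=2$. Our estimates use $f\geq2$, so we do not reprove \cite{BG13}.

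The idea of the proof is that $\Vbar$ can be read off from a single exponent in the Hahn series expansion of a period $Y$ of $V$. The coefficients of $Y$ satisfy an infinite Hankel system, and \eqref{rules} is Gaussian elimination on the dominant part of that system. Several ingredients come from elsewhere. The digits $a_i$ are essentially the tame signature of \cite{DDR16}. Equation \eqref{defb} makes Kisin's construction \cite{Kis06} explicit, and its derivative plays the role of the monodromy condition used by Bergdall and Levin \cite{BL22}. The description of Witt vectors by Hahn series is as in \cite{Ked01}. The recursion for $T_k$ is a form of the folding lemma for continued fractions \cite{PS92}.

\subsection{Notation}\label{notation}
Let $\omega:G_K\to\Fpbar^\times$ be the character given, through $\iota_0$, by the action on $(-p)^{1/(q-1)}$. Then $\det\Vbar=\omega^H$. Let $\unr(\overline\mu)$ be the unramified character sending arithmetic Frobenius to $\overline\mu$. Let $\omega_2$ be a fundamental character of level $2f$ with $\omega_2^{q+1}=\omega$. We write $\ind(\omega_2^n)$ for the representation induced from the unramified quadratic extension of $K$ which has determinant $\omega^n$ and restriction to inertia $\omega_2^n\oplus\omega_2^{qn}$. It is reducible if $q+1\mid n$. We work over a sufficiently large finite extension $E$ of $\Qp$, with residue field $\F$. The letter $i$ always denotes an integer, and $\partial=u\,d/du$.

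\section{Combinatorial lemmas}\label{comb}

Here we construct pivot systems and establish the inequalities that will control our error terms. Put
\[\beta_k=\min(\delta_k/2,\ \delta_k-\delta_{k^+}).\]

\begin{lemma}\label{close}
The close indices are the integers $c=i-1$ of the following two types.
\begin{enumerate}
\item[(I)] $(a_i,a_{i+1})=(2,1)$. Here $c^+=i-\frac12$ and $c^*=i$.
\item[(II)] $(a_i,\dots,a_l)=(1,p-1,\dots,p-1,p)$ for some $l>i$. Here $c^+=i$ and $c^*=l$.
\end{enumerate}
No index strictly between $c$ and $c^*$ is close, and $\beta_c=p^{-i}>\delta_{c^+}/2\geq\delta_{c^{++}}$. The sequence $(\beta_k)$ is strictly decreasing.
\end{lemma}
\begin{proof}
We have $p^i\delta_{i-1}=\gamma_i+a_i$. If $i-\frac12\in I$ then $\gamma_i<1$, so $i-\frac12$ is not close, and $i-1$ is close exactly when $a_i=2$. Otherwise $i-1$ is close exactly when $a_i=1$ and $\gamma_i>1$. Since $p\gamma_i=a_{i+1}+\gamma_{i+1}$, this is condition (II), and then $\gamma_i-1=p^i\delta_l$. In both cases $p^i(\delta_c,\delta_{c^+},\delta_{c^*})=(\gamma+2,\gamma+1,\gamma)$ with $0<\gamma<1$. The remaining assertions follow by inspection.
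\end{proof}

In particular $z_{c^+}=y_{c^+}$ for every close $c$.

\begin{lemma}\label{exist}
Every nonzero quasi-periodic sequence $(y_k)_{k\in I}$ has a pivot system. If no index is close, it has a strict one.
\end{lemma}
\begin{proof}
Suppose first that $y_{c^+}=0$ for all close $c$, so that $z=y$. Run \eqref{rules} from $T_0=T$ and put $\Psi(T)=T_f+s$. This function is continuous and piecewise linear over $\Q$, with slopes $\pm1$. It equals $T+s$ for $T\ll0$, and it is bounded above because $T_k\leq v(y_k)/2$. So it has a rational fixed point. If a tie $v(y_k)=2T_{k^-}$ occurs there, then looking at the first tie shows that $\Psi$ is locally symmetric about the fixed point. It is therefore the identity on an interval. Ties occur for only finitely many $T$, so we obtain a strict system.

Now let $n$ be close with $y_{n^+}\neq0$. Run \eqref{rules} from $z_n=z$ and $T_{n^-}=T\in\mathbb R$, and put $\Psi(z,T)=(\alpha^2z_{n+f},\,T_{(n+f)^-}+s)$. We identify $(z,T)$ with the disc $\{z':v(z'-z)\geq2T\}$. Changing $z_k$ by an element of valuation at least $2T_{k^-}$ does not change $T_k$. If $k\in S$ is close, it changes $z_{k^*}$ by an element of valuation at least
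\begin{equation}\label{radii}
2v(y_{k^+})-2T_k\geq2T_{k^+}\geq2T_{(k^*)^-}.
\end{equation}
When $v(z_k)=2T_{k^-}$, the same bound holds for the whole correction $y_{k^+}^2/z_k$. Hence $\Psi$ is a continuous self-map of the tree of discs. Its second coordinate is bounded above, and $\Psi(z,T)=(y_n,T+s)$ for $T\ll0$.

For a given $S$, the map $M:z\mapsto\alpha^2z_{n+f}$ is either constant or the composite of the M\"obius maps $z\mapsto y_{c^*}-y_{c^+}^2/z$ for $c=n,n^*,\dots$. Only finitely many maps $M$ arise. Let $Z$ be a finite set containing $y_n$ and the fixed points of each $M\neq\mathrm{id}$. For large $C$, the discs meeting $Z$ with $|T|\leq C$ form a finite tree. The composite of $\Psi$ with the nearest-point retraction onto this tree has a fixed point. Take one, $x=(z,T)$, with $T$ minimal. Then $T$ is rational, $|T|<C$, and $\Psi(x)$ is either $x$ or a disc inside $x$ not meeting $Z$. For the map $M$ attached to $x$ we have $M(x)\subset\Psi(x)\subset x$.

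Suppose that $M(x)=x$. Then equality holds in \eqref{radii} for $k=n,n^*,\dots$. Lowering $T$ slightly raises each such $T_k$, and lowers $T_{k^+}$ and $T_{(k^*)^-}$, by the same amount. A slightly larger disc is then fixed, contrary to minimality. So $M$ strictly contracts $x$, and has a fixed point $z'\in\Psi(x)\cap Z$. Thus $\Psi(x)=x$, and $(z',T)$ generates a pivot system.
\end{proof}

For the rest of this section fix a pivot system. Write $T_k^-=T_{k^-}$ and $\sigma_k=T_k^-+T_k$, so that $v(z_k)\geq\sigma_k$, with equality for $k\in S$. These sequences are non-increasing. Since $f\geq2$ we have
\begin{equation}\label{two}
T_{i-1}^--T_i\leq T_{i-2}-T_i\leq s<1.
\end{equation}
Call $i$ \emph{isolated} if $a_{i+1}=\dots=a_{i+f-1}=1$, and \emph{exceptional} if in addition $a_i=2$. For $x>0$ put
\[\Theta_i(x)=\max\{T_j^-+T_k^-:\ j,k\in I,\ p^i(\beta_j+\beta_k)<\gamma_i+x\}.\]

\begin{lemma}\label{theta}
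\begin{enumerate}
\item $\Theta_i(4)\leq T_{i-2}^-+T_{i-1}^-$, and $\Theta_i(n)\leq\sigma_{i-1}+n-2$ for all integers $n\geq3$.
\item $\Theta_i(1/p)\leq T_{i-1}^-+T_i^-$.
\item If $a_i,a_{i+1}\geq2$, then $\Theta_i(1)\leq\sigma_{i-1}$.
\item If $i$ is isolated and $a_i\geq3$, then $\Theta_i(2)\leq\sigma_{i-1}$.
\item If $i$ is exceptional, then $\Theta_i(1+1/p)\leq\sigma_{i-1}$ and $\Theta_i(1/p)\leq\sigma_{i-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{close}, $p^i\beta_k\geq\min(\frac{\gamma_i+1}2,1)$ for $k<i$. Applying this at $i-r$ gives
\[p^i\beta_k\geq\min\Bigl(\frac{\gamma_i+a_i+3}2,\,3\Bigr)\ \ (k<i-1),\qquad
p^i\beta_k\geq\frac{3^{r+1}}4\ \ (k<i-r,\ r\geq1).\]
Let $j\leq k$ be a pair occurring in $\Theta_i(x)$, and recall that $\gamma_i\leq\frac32$.

If $x\leq4$, these bounds give $j\geq i-2$ and $k\geq i-1$. If $x=n\geq5$ they give $j\geq i-n+3$, so $T_j^--T_{i-1}\leq\lceil\frac{n-3}2\rceil$. Together with \eqref{two} this proves (1).

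If $x\leq1$ then $j\geq i-1$, and if $x=1/p$ then also $k\geq i$. This proves (2).

In (3) and (4) the index $i-1$ is not close, so $2p^i\beta_{i-1}=\gamma_i+a_i$, and therefore $k>i-1$. Also $j\geq i-1$; in (4) this uses $\gamma_i<1$.

In (5) we have $\gamma_i\leq2/p\leq1-1/p$ and $p^i\beta_{i-1}=1$. So $j\geq i-1$ and $k>i-1$ when $x=1+1/p$, while $j>i-1$ and $k\geq i$ when $x=1/p$.
\end{proof}

Say that a real sequence $(B_i)_{i\in\Z}$ is a \emph{gauge} if it is non-increasing, $B_{i+f}=B_i-2s$, and $B_{i-1}-B_i\leq a_i-1$ for every non-exceptional $i$. Gauges exist, because $\sum_{i=1}^f(a_i-1)\geq2$ when no index is exceptional. Every gauge satisfies $B_{i-1}-B_i<\min(a_i,2)$.

\begin{lemma}\label{gauge}
For $c$ of type \textup{(II)} put $\sigma'_c=\sigma_{c+1}-(T_c^--T_{c+1})$. There is a gauge such that:
\begin{enumerate}
\item $B_i\leq\sigma_i$ for all $i$, $B_{c^*}\leq\sigma_c'$ for $c$ of type \textup{(II)}, and $B_i+1\leq\sigma_{i-1/2}$ for exceptional $i$;
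\item $B_i+2>\sigma_{i-1}$ for all $i$;
\item $B_i+2>T_{i-2}^-+T_{i-1}^-$ unless $i$ is isolated;
\item $B_i+1>\sigma_{i-1}$ if $a_i,a_{i+1}\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that some index, say $0$, is exceptional. Then there is no index of type (II), and (4) is vacuous. Take $B_i=\min(\sigma_{f-1},\sigma_{-1/2}-1)$ for $0\leq i<f$. This exceeds $\sigma_{-1}-2$, which gives (2) and (3).

Otherwise put $C(i,n)=\sum_{i<t\leq n}(a_t-1)$, which is $0$ for $n\leq i$. Let $B_i$ be the least of the numbers $\sigma_n+C(i,n)$, for $n\in\Z$, and $\sigma_c'+C(i,c^*)$, for $c$ of type (II). The minimum exists since $C(i,i+f)\geq2>2s$, and it defines a gauge satisfying (1). We check (2)--(4) for each possible minimum.

If $i\leq c+1$ then $\sigma_c'+C(i,c^*)>\sigma_{c+1}+C(i,c+1)$, because $a_{c^*}=p$. If $i\geq c+2$ then $\sigma'_c\geq\sigma_{i-1}-s$ and
\[\sigma_c'=T_c^-+T_{c+1}^--2(T_c^--T_{c+1})\geq T_{i-2}^-+T_{i-1}^--2s,\]
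which suffices.

For the other terms we may assume that $i\leq n<i+f$. Then $\sigma_n\geq\sigma_{i-1}-2s$. This gives (2), and by \eqref{two} it also gives (3) and (4) when $C(i,n)\geq1$. Suppose that $C(i,n)=0$. In (3) we then have $n\leq i+f-2$, so $\sigma_n\geq\sigma_{i-2}-2s$. In (4) we have $n=i$ and $T_i^-=T_{i-1}$, so $\sigma_i\geq\sigma_{i-1}-s$.
\end{proof}

\section{Filtered modules and Hahn series: definitions and lemmas}

We begin with the system \eqref{defb}. Write $b_i=\sum_jb_{i,j}u^{N_i-j}$. The condition $b_i\in\mathcal N_i$ says that $b_{i,j}=0$ if $j<0$, or if $j>0$ and $j\equiv a_i\pmod p$.

\begin{lemma}\label{normal}
The system \eqref{defb} has a unique solution.
\end{lemma}
\begin{proof}
Since $\alpha^2\neq p^{\sum h_i}$, the operator $p^{\sum h_i}-\alpha^2\varphi^f$ is bijective on functions on the open unit disc. So the first equation determines $(X_i)$ from $(b_i)$. We have $\sum_{i=1}^f\dim\mathcal N_i=\sum(N_i-m_{i-1})=\sum h_i$. It is therefore enough to show that $b=0$ if $(u+p)^{h_i}$ divides $X_i$ for all $i$.

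In that case $Z_i=X_i/\lambda_i=\sum_jZ_{i,j}u^{m_i-j}$ converges for $v(u)>1/p$, and $(u+p)^{h_i}Z_i=\varphi(Z_{i-1})+b_i$. That is,
\[\sum_{k\geq0}\binom{h_i}kp^kZ_{i,j-k}=Z_{i-1,l}+b_{i,j},\qquad j=a_i+pl,\]
where $Z_{i-1,l}=0$ if $l\notin\Z$. If $Z\neq0$, choose $(i,j)$ minimising $v(Z_{i,j})-j+2si/f$, with $j$ as small as possible. For $l\geq0$ we have $a_i+pl-l\geq1>2s/f$, so the equations show that no $Z_{i-1,l}$ with $l\geq0$ attains the minimum. Hence $j<0$. Now the left side has the valuation of $Z_{i,j}$, while the right side has larger valuation because $l\geq j$. So $Z=0$ and $b=0$.
\end{proof}

The next estimate is the reason that the size of the weights plays no further role.

\begin{lemma}\label{tail}
Let $(B_i)$ be a gauge. Suppose that for each $i$, either $v(g_{i,0})\geq B_i$, or $v(y_i-\rho g_{i,1})\geq B_i$ for some $\rho$ with $v(\rho)>-1$. Suppose also that $v(g_{i,1})\geq B_i+1$ for exceptional $i$. Then $v(g_{i,j})\geq B_i+j$ for all $i$ and $j$.
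\end{lemma}
\begin{proof}
As $X_i$ is constant modulo $(u+p)^{h_i}$, the series $W_i=(u+p)\partial X_i/\lambda_i=\sum_jW_{i,j}u^{m_i+1-j}$ converges for $v(u)>1/p$. Differentiating \eqref{defb} gives
\[(u+p)^{h_i-1}W_i=\frac{\varphi(W_{i-1})}{1+u^p/p}+\partial b_i+\ell_ib_i,\]
where $\ell_i=\partial\log\varphi(\lambda_{i-1})=\sum_{k\geq1}\ell_{i,k}u^{pk}$ and $v(\ell_{i,k})\geq1-k$. Comparing coefficients on $1/p<v(u)<1$, we get
\begin{equation}\label{ode}
\sum_{k\geq0}\binom{h_i-1}kp^kW_{i,j-k}=W^\sharp_{i,j}+(N_i-j)b_{i,j}+\sum_{k\geq1}\ell_{i,k}b_{i,j+pk}.
\end{equation}
Here $W^\sharp_{i,j}=\sum_{k\geq0}(-p)^{-k}W_{i-1,l+k}$ if $j=a_i+p(l-1)$ with $l\in\Z$, and $W^\sharp_{i,j}=0$ otherwise.

Let $\nu$ be the least of all the numbers $v(W_{i,j})-j-B_i$ and $v(b_{i,j})-j-B_i$, and call a coefficient \emph{critical} if it attains $\nu$. We have $v(g_{i,j})\geq\nu+j+B_i$, so we assume that $\nu<0$ and seek a contradiction. The hypotheses, and the inequality $B_i-B_{i+1}<a_{i+1}$, show that $b_{i,0}=g_{i,0}$ is not critical. Nor is $b_{i,1}$ when $i$ is exceptional. The last sum in \eqref{ode} has valuation greater than $\nu+j+B_i$.

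\emph{No $W_{i,j}$ with $j\geq2$ is critical.} By \eqref{ode}, $v(W^\sharp_{i,j})\geq\nu+j+B_i$ for all $j$. Since $W_{i-1,l}=W^\sharp_{i,j}+p^{-1}W^\sharp_{i,j+p}$, we obtain
\[v(W_{i-1,l})-l-B_{i-1}\geq\nu+(a_i-1)+(p-1)(l-1)-(B_{i-1}-B_i).\]
This proves the claim. It also shows that $W_{i-1,1}$ can be critical only if $B_{i-1}-B_i\geq a_i-1$.

\emph{No $W_{i,j}$ with $j\leq0$ is critical.} Otherwise take one with $j$ minimal. Then $v(W^\sharp_{i,j})=\nu+j+B_i$, so $j=a_i+p(l-1)$ with $l\leq0$. But $v(W^\sharp_{i,j})\geq\nu+l+B_{i-1}$, and $l\geq j$, with equality only if $l=0$ and $a_i=p$. So $j=0$, $a_i=p$, $B_{i-1}=B_i$, and some $W_{i-1,k}$ with $k\geq0$ is critical. By the previous paragraph $k=0$. Repeating the argument shows that $B$ is constant, which is false.

\emph{No $W_{i,1}$ is critical.} Suppose that no index is exceptional and that $W_{i-1,1}$ is critical. Then $B_{i-1}-B_i=a_i-1$, and \eqref{ode} for $j=a_i$ shows that $W_{i,1}$ is critical. Repeating gives $2s=\sum_{i=1}^f(a_i-1)\geq2$, which is false. If instead $i_0$ is exceptional, apply \eqref{ode} with $j=1$ to $i=i_0,i_0+1,\dots,i_0+f-1$ in turn.

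So some $b_{i,j}$ with $j\not\equiv a_i\pmod p$ is critical. Since $N_i-j$ is then a unit, this contradicts \eqref{ode}.
\end{proof}

If $y$ were zero, we could apply the lemma with arbitrarily large gauges and conclude that $b=0$. So $y\neq0$, and Lemma~\ref{exist} applies to it.

We turn to periods. Let $C=\widehat{\overline K}$, and embed $C^\flat$ in the algebraically closed field $\mathbb K=\Fpbar((u^\Q))$ of Hahn series, sending $(-p)^\flat$ to $u$. The group $\Hom(\Q/\Z,\Fpbar^\times)$ acts on $\mathbb K$ by $u^\theta\mapsto\chi(\theta)u^\theta$. Let $\Fr$ be the automorphism raising each coefficient to the power $q$. These automorphisms fix $\F_q((u))$. The group $\Gamma$ which they generate therefore maps to $G_\infty$, and its image is dense in the tame quotient of $G_K$. The element $\Fr$ is an arithmetic Frobenius with $\omega(\Fr)=1$.

Extend $\iota_0$ to the residue field of $C$. Say that a semisimple mod $p$ representation of $G_K$ or $G_\infty$ \emph{contains} $(\theta,\overline\mu)$ if its restriction to inertia contains $\chi\mapsto\chi(\theta)$ and if, when $(q-1)\theta\in\Z[1/p]$, it contains $\omega^{(q-1)\theta}\unr(\overline\mu)$. This depends only on $\theta$ modulo $\Z[1/p]$. A $2$-dimensional semisimple representation is determined by its determinant and by any one pair which it contains.

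For $r>0$ let $\mathcal H_r$ be the Banach ring of series $Y=\sum_{\theta\in\Q}Y[\theta]u^\theta$ such that $w_r(Y)=\inf(v(Y[\theta])+r\theta)>-\infty$ and each set $\{\theta:v(Y[\theta])+r\theta\leq n\}$ is well-ordered. We write $[Y]_{<d}$ for the sum of the terms with $\theta<d$.

The series over $W(\Fpbar)$ with exponents in $\Q_{\geq0}$, and with well-ordered support modulo each power of $p$, form a strict $p$-ring with residue ring $\mathcal O_{\mathbb K}$. This ring is thus $W(\mathcal O_{\mathbb K})$. Consequently the completion $\mathbf B$ of $W(\mathcal O_{C^\flat})[1/p]$ for $w_{1/2}$ embeds in $\mathcal H_{1/2}$, with coefficients in $\breve K=W(\Fpbar)[1/p]$, compatibly with $\varphi$ and $\Gamma$. We use the standard facts that, for $p>2$,
\[B^+_{\mathrm{cris}}\subset\mathbf B\subset B^+_{\mathrm{dR}},\qquad
\mathbf B\cap\Fil^hB_{\mathrm{dR}}=(u+p)^h\mathbf B,\]
and $V=\Hom_{K\otimes E,\varphi,\Fil}(D,B^+_{\mathrm{cris}}\otimes_{\Qp}E)$; see \cite[Chapters 1 and 2]{FF18} and \cite[\S5.3]{Fon94}.

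Choose an eigenvector $\mathbf v\in V$ of $\Fr$, with eigenvalue $\mu\in\mathcal O_E^\times$. The coefficients of the elements of $\mathbf v(D_i)$ lie in the $E$-line $(\breve K\otimes_{K,\iota_i}E)^{\Fr=\mu}$. Choose generators $\xi_i$ of these lines with $\varphi(\xi_{i-1})=\xi_i$, so that $\xi_{i+f}=\mu\xi_i$. Write $\mathbf v(e_0)=\xi_0Y$. Then $Y$ has coefficients in $E$, and it is nonzero because $V$ is irreducible. We have $\mathbf v(e_i)=\xi_iY(u^{p^i})$ and
\begin{equation}\label{period}
Y(u^q)=\alpha\mu^{-1}Y(u).
\end{equation}
In particular all exponents of $Y$ are positive. From now on series have coefficients in $E$, and $\varphi$ acts only on $u$.

\begin{lemma}\label{readoff}
If $Y[\theta]\neq0$, then $\Vbar$ contains $(\theta,\overline\mu)$.
\end{lemma}
\begin{proof}
Evaluating at $e_0$ and taking the coefficient of $u^\theta$ gives a map $V\to\breve K\otimes_{K,\iota_0}E$ which does not kill $\mathbf v$. It is $\Gamma$-equivariant, where $\chi$ acts on the target by the Teichm\"uller lift of $\chi(\theta)$. So this character of $\Hom(\Q/\Z,\Fpbar^\times)$ occurs in $V$. If $(q-1)\theta\in\Z[1/p]$, the line $E\xi_0$ is $\Gamma$-stable and is a subquotient of $V|_\Gamma$. As $\Vbar$ is tame, the lemma follows.
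\end{proof}

Put
\[\Omega_i=\prod_{n\geq1}(1+pu^{-1/p^n})^{-h_{i+n}}=\sum_{m\geq0}p^m\Omega_{i,m},\]
the product being expanded formally in $p$. Here $\Omega_{i,0}=1$, and $\Omega_{i,m}$ is a Hahn series over $\Z$ with exponents in $[-m/p,0]$. So $\Omega_i\in\mathcal H_r$ for $r<p$. Put $G_i=\Omega_i\sum_jg_{i,j}u^{-\gamma_i-j}\in\mathcal H_{1/2}$.

\begin{lemma}\label{hankel}
For every $\eta>0$ we have $\sum_{i\in\Z}\bigl(G_i(u^{1/p^i})\,Y\bigr)[-\eta]=0$.
\end{lemma}
\begin{proof}
Since $\mathbf v$ respects filtrations and $\varphi(\lambda_{i-1})$ is a unit of $\mathbf B$, we can write $\mathbf v(e_i')+X_i\mathbf v(e_i)=\xi_i\lambda_iY_i'$, where $Y_i'\in\mathcal H_{1/2}$ has no negative exponents. By \eqref{defb},
\[\varphi(Y'_{i-1})=(u+p)^{h_i}Y_i'-b_iY(u^{p^i}).\]
Put $Z_i=u^{-m_i-\gamma_i}\Omega_iY_i'\in\mathcal H_{1/2}\cap\mathcal H_{p/2}$. As $\varphi(\Omega_{i-1})=(1+p/u)^{-h_i}\Omega_i$, we get $Z_i-\varphi(Z_{i-1})=G_iY(u^{p^i})$. So the $i$th term of the sum is $Z_i[-p^i\eta]-Z_{i-1}[-p^{i-1}\eta]$. Now $Z_{i+f}=(\alpha\mu)^{-1}Z_i$, whence
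\[v(Z_i[-p^i\eta])\geq p^i\eta/2-si/f+O(1).\]
This tends to infinity as $i\to\pm\infty$, so the sum telescopes to zero.
\end{proof}

The same estimate applies to the individual products of coefficients of $G_i$ and $Y$, so the sum may be rearranged freely.

\section{Computations with periods}

Fix a pivot system for $(y_k)$. For close $c\in S$ put $\rho_c=y_{c^+}/z_c$, so that
\begin{equation}\label{rho}
y_{c^*}-z_{c^*}=\rho_cy_{c^+},\qquad v(\rho_c)\geq T_{c^+}-T_c^->-1.
\end{equation}
Let $G=\sum_{k\in I}y_ku^{-\delta_k}$. By \eqref{period} the sum defining $(GY)[-\eta]$ converges for $\eta>0$. We first show that only this part of Lemma~\ref{hankel} matters.

\begin{lemma}\label{errors}
Suppose that $v(Y[\theta])\geq-T_k$ whenever $\theta<\beta_k$. Then $v((GY)[-\eta])>T_k^-$ whenever $\eta>\beta_k$.
\end{lemma}
\begin{proof}
Take the gauge of Lemma~\ref{gauge}. We have $v(z_i)\geq B_i$. If $y_i\neq z_i$, then $i=c^*$. By \eqref{rho}, $y_i-z_i$ is $\rho_cg_{i,1}$ in type (I), and has valuation at least $\sigma'_c\geq B_i$ in type (II). For exceptional $i$ we have $v(g_{i,1})\geq\sigma_{i-1/2}\geq B_i+1$. So Lemma~\ref{tail} gives $v(g_{i,j})\geq B_i+j$.

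The series $G_i$ is the sum of the terms $g_{i,j}p^m\Omega_{i,m}u^{-\gamma_i-j}$. After the substitution $u\mapsto u^{1/p^i}$, the series $G$ is made up of those with $(j,m)=(0,0)$ or $(a_i,0)$, together with $(1,0)$ if $i-\frac12\in I$. Any exponent $\theta$ of $Y$ satisfies $\beta_l\leq\theta<\beta_{l^-}$ for some $l$, and then $v(Y[\theta])\geq-T_l^-$. By Lemma~\ref{hankel} it therefore suffices to show that every other pair $(j,m)$ satisfies
\[v(g_{i,j})+m>\Theta_i(j+m/p).\]

If $j+m\geq3$, this follows from Lemmas \ref{theta}(1) and \ref{gauge}(2). If $j+m=2$ and $i$ is not isolated, use Lemmas \ref{theta}(1) and \ref{gauge}(3). If $j+m=2$ and $i$ is isolated, use Lemmas \ref{theta}(4),(5) and \ref{gauge}(2), noting that $(2,0)$ belongs to $G$ when $i$ is exceptional. If $(j,m)=(1,0)$ then $a_i,a_{i+1}\geq2$, and Lemmas \ref{theta}(3) and \ref{gauge}(4) apply.

There remains $(j,m)=(0,1)$. Write $g_{i,0}=z_i-g_{i+1,a_{i+1}}+(y_i-z_i)$, and recall that $\Theta_i(1/p)\leq T_{i-1}^-+T_i^-$. We treat the three summands in turn.

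First, $1+v(z_i)\geq1+\sigma_i>T_{i-1}^-+T_i^-$ by \eqref{two}.

Next, $1+v(g_{i+1,a_{i+1}})\geq1+a_{i+1}+B_{i+1}$. If $a_{i+1}\geq2$, this exceeds $1+\sigma_i$. If $a_{i+1}=1$ then $i+1$ is not isolated, and Lemma~\ref{gauge}(3) applies.

Finally, suppose that $i=c^*$ with $c\in S$. In type (II) we have $1+v(y_i-z_i)>\sigma_{c+1}\geq\sigma_{i-1}\geq T_{i-1}^-+T_i^-$. In type (I) with $i$ not isolated, \eqref{rho} and Lemma~\ref{gauge}(3) give
\[1+v(\rho_cg_{i,1})\geq2+B_i+T_i^--T_{i-1}^->T_{i-2}^-+T_i^-.\]
In type (I) with $i$ isolated, $i$ is exceptional. Then $1+v(\rho_cg_{i,1})>\sigma_{i-1/2}$, and we use Lemma~\ref{theta}(5).
\end{proof}

\begin{lemma}\label{vector}
There is a vector $w=(w_1,w_2)\in\F((u^\Q))^2$ with $w(u)=\overline\mu P(u^q)w(u^q)$, such that some exponent of $u^{\delta_0}w_1$ or of $w_2$ is congruent modulo $\Z[1/p]$ to an exponent of $Y$.
\end{lemma}
\begin{proof}
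Put $Y_k=(1+\rho_ku^{\beta_k})Y$ if $k\in S$ is close, and $Y_k=Y$ otherwise. Put
\[d_k=\delta_k-\beta_k=\max(\delta_k/2,\delta_{k^+}),\qquad R_k=\sum_{j\leq k}[z_ju^{-\delta_j}Y_{j^-}]_{<0}.\]
By \eqref{period} the sum converges $p$-adically, uniformly in the exponent. So $R_k$ has bounded coefficients, and has well-ordered support modulo each power of $p$. Clearly
\begin{equation}\label{first}
R_k=R_{k^-}+[z_ku^{-\delta_k}Y_{k^-}]_{<0}.
\end{equation}
We claim that for $k\in S$ we also have
\begin{equation}\label{second}
[R_{k^-}+z_ku^{-\delta_k}Y_k]_{<-\beta_k}=[GY]_{<-\beta_k}.
\end{equation}
Indeed, for close $c\in S$ we have $z_{c^+}\rho_cu^{\beta_c-\delta_{c^+}}=(y_{c^*}-z_{c^*})u^{-\delta_{c^*}}$. So if $k$ is not close, the two series in \eqref{second} differ by multiples of the $u^{-\delta_j}Y$ with $j>k$, and $\delta_{k^+}\leq\beta_k$. If $k$ is close, then $z_ku^{-\delta_k}Y_k$ supplies the term $y_{k^+}u^{-\delta_{k^+}}Y$ as well, and $\delta_{k^{++}}\leq\beta_k$.

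Consider the vectors $\mathbf w_k=(\varpi_k^{-1}R_k,\ \varpi_k[Y_k]_{<d_k})$. By \eqref{period} they satisfy $\mathbf w_{k+f}(u^q)=\mu^{-1}\mathbf w_k(u)$. We may therefore scale $\mathbf v$ so that they are all integral and their reductions $\overline{\mathbf w}_k$ are not all zero. As $[Y_k]_{<\beta_k}=[Y]_{<\beta_k}$ and $\beta_k\leq d_k$, the hypothesis of Lemma~\ref{errors} then holds.

Let $\mathcal O=\F[[u^\Q]]$ and $L_k=\mathcal O\oplus u^{d_k}\mathcal O$. We claim that
\begin{equation}\label{step}
\overline{\mathbf w}_k\equiv A_k\overline{\mathbf w}_{k^-}\pmod{L_k}.
\end{equation}
In the first coordinate this is \eqref{first}, because $d_{k^-}\geq\delta_k$. In the second coordinate, for $k\in S$, it follows from \eqref{second} and Lemma~\ref{errors}, on multiplying by $\varpi_kz_k^{-1}u^{\delta_k}$. For $k\notin S$ we need $[Y_{k^-}]_{<d_k}=[Y]_{<d_k}$. This holds because $d_{c^+}=\delta_{c^+}/2<\beta_c$ for close $c$.

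Each $A_k$ maps $L_{k^-}$ into $\mathcal O\oplus u^{\delta_k}\mathcal O\subset L_k$. Since $\delta_k>d_k$ for all $k$, it follows that $A_kA_{k^-}L_{k^{--}}\subset u^\varepsilon L_k$ for some $\varepsilon>0$ when $k\in S$. So the operator $\Phi(w)=\overline\mu P(u^q)w(u^q)$ preserves $L_0$ and is topologically nilpotent on it. By \eqref{step} and periodicity, $\overline{\mathbf w}_0\neq0$ and $\Phi(\overline{\mathbf w}_0)\equiv\overline{\mathbf w}_0\pmod{L_0}$. Hence $w=\lim\Phi^n(\overline{\mathbf w}_0)$ is fixed by $\Phi$, and it contains every term of $\overline{\mathbf w}_0$. All the $\delta_k$ are congruent modulo $\Z[1/p]$, and $\beta_c\in\Z[1/p]$ for close $c$. This gives the last assertion.
\end{proof}

\begin{cor}\label{main}
We have $\Vbar|_{G_\infty}\cong\mathbb V(Q)^{\mathrm{ss}}$. If the pivot system is strict, then formulae \textup{(1)} and \textup{(2)} of Theorem~\ref{A} hold.
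\end{cor}
\begin{proof}
Take a nonzero $\xi\in\Fpbar\otimes_{\F_q}\F$ with $\varphi^f(\xi)=\overline\mu\xi$. Then $\xi\cdot(u^{\delta_0}w_1,w_2)$ solves the \'etale equation defining $\mathbb V(Q)$, so it lies in $\mathbb V(Q)$. It is an eigenvector of $\Fr$ with eigenvalue $\overline\mu$. By Lemma~\ref{vector} and the argument of Lemma~\ref{readoff}, the representations $\mathbb V(Q)^{\mathrm{ss}}$ and $\Vbar$ contain a common pair $(\theta,\overline\mu)$. Since $\det Q=u^{-(q-1)\delta_0}$, both have determinant $\omega^{(q-1)\delta_0}=\omega^H$. So they are isomorphic.

For a strict system, $A_k=1$ when $k\notin S$. If $n$ is odd then $Q$ is antidiagonal, so $\mathbb V(Q)$ is induced. The second coordinate satisfies $w_2=-u^{(1-q)d}\varphi^{2f}(w_2)$, so it is a multiple of $u^{(q-1)d/(q^2-1)}$. This gives (1). If $n$ is even then $Q$ is diagonal, with lower entry
\[(-1)^{n/2}\frac{\zeta_{k_1}\zeta_{k_3}\cdots}{\zeta_{k_2}\zeta_{k_4}\cdots}\,u^{-d}.\]
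The factors $\varpi_k$ in this quotient telescope to $\varpi_f/\varpi_0=\alpha^{-1}$, which gives (2).
\end{proof}

\begin{cor}\label{discs}
Suppose that $f=2$, $(a_1,a_2)=(1,p)$, $y_1\neq0$, and $\tau=-\alpha y_2/y_1$ is integral. Then $\omega^{-p}\otimes\Vbar$ is unramified, with trivial determinant and Frobenius trace $\overline\tau$.
\end{cor}
\begin{proof}
Here $I\cap(0,2]=\{1,\frac32,2\}$, and the close indices are the even integers, with $0^*=2$. Scaling $x$ does not change $V$, so we may assume that $y_1=1$. Lemma~\ref{tail}, with $B_1=0$ and $B_2=-2s$, gives $v(y_{3/2})\geq1-2s>-s$. Take $\mu$ with $\mu+\mu^{-1}=\tau$. For small rational $\varepsilon>0$, the values $z_2=-\mu/\alpha$, $T_0=s/2-\varepsilon$ and $T_1=T_{3/2}=-T_0$ define a strict pivot system with $S\cap(0,2]=\{1,2\}$. We have $d=p$ and $H\equiv2p\pmod{q-1}$, so formula (2) gives the result.
\end{proof}

It remains to compare $x$ and $y$ in parallel weight.

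\begin{lemma}\label{unit}
If $h_i=h\geq2$ for all $i$, then $g_{i,0}=C(x_i+\sum_{n\neq0}c_nx_{i-n})$, where $C\neq0$ and $v(c_n)\geq\max(0,-n)$.
\end{lemma}
\begin{proof}
We drop the index $i$ from $a_i,m_i,N_i,\mathcal N_i,\lambda_i,\ell_i$. We have $m\geq0$, so the elements of $\mathcal N$ vanish at $0$. Let $\mathcal N^0\subset\mathcal N$ consist of those of degree less than $N$. For $t\in\Qpbar$ and $b\in\mathcal N$, put $X_b=(p^h-t\varphi)^{-1}(\varphi(\lambda)b)$. In fixed bases, let $D_1(t)$ and $D_2(t)$ be the determinants of the maps
\[b\mapsto X_b\bmod(u+p)^h\ \text{ on }\mathcal N,\qquad b\mapsto\partial X_b\bmod(u+p)^{h-1}\ \text{ on }\mathcal N^0.\]
They are entire functions of $t$. The sequence $x$ is a sum of sequences satisfying $x_{i-1}=tx_i$, with $t^f=\alpha^2$ and hence $0<v(t)<1$. For such a sequence, Cramer's rule gives $g_{i,0}=x_iD_2(t)/D_1(t)$, up to a nonzero constant independent of $t$.

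We will show that $D_1$ and $D_2$ have no zeros on the annulus $0<v(t)<1$, and that there
\begin{equation}\label{winding}
D_j(t)/D_j(t')\equiv(t/t')^m\quad\text{modulo the maximal ideal, whenever }v(t)=v(t').
\end{equation}
It follows that $D_2/D_1$ is a unit on the annulus whose dominant monomial is constant, which is the assertion of the lemma.

Choose a rational $r$ with $\max(v(t),1/p)<r<1$. Let $\mathcal B$ be the Banach space of functions on $v(u)\geq r$ vanishing at $0$. Define $\mathcal A_1(t):\mathcal B\oplus\mathcal N\to\mathcal B$ and $\mathcal A_2(t):\mathcal B\oplus\mathcal N^0\to\mathcal B$ by
\begin{align*}
\mathcal A_1(t)(Z,b)&=(u+p)^hZ-t\varphi(Z)-b\\
&=\varphi(\lambda)^{-1}(p^h-t\varphi)(\lambda Z-X_b),\\
\mathcal A_2(t)(W,b)&=(u+p)^{h-1}W-t\varphi(W)/(1+u^p/p)-\partial b-\ell b\\
&=\varphi(\lambda)^{-1}(p^h-pt\varphi)\bigl(\lambda W/(u+p)-\partial X_b\bigr).
\end{align*}
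The operator $\varphi$ is compact on $\mathcal B$, with Fredholm determinant $1$ (see \cite{Ser62} for these determinants). So $\mathcal A_j(t)$ is invertible if and only if $D_j(t)\neq0$, and $\det(\mathcal A_j(t)\mathcal A_j(t')^{-1})=D_j(t)/D_j(t')$.

We now find the dominant term, for $w_r$, in the image of each monomial. For $u^n\in\mathcal B$ with $1\leq n\leq m$ it is $-tu^{pn}$, because $r(a-1)>v(t)$. For $n>m$ it is $u^{n+h}$ if $j=1$, and $u^{n+h-1}$ if $j=2$. (When $j=1$ and $a=p$, first replace $(u^{m+1},0)$ by $(u^{m+1},-tu^N)$; this change of basis has determinant $1$.) For a monomial $b$ it is $-b$ or $-\partial b$. In each case every positive power of $u$ occurs exactly once, and the domination is uniform.

Thus $\mathcal A_j(t)=(1+\mathcal E_j(t))\mathcal A_j^0(t)$, where $\|\mathcal E_j(t)\|<1$ and $\mathcal A_j^0(t)$ is a monomial isomorphism in which $t$ occurs in exactly $m$ entries. The differences $\mathcal E_j(t)-\mathcal E_j(t')$ are compact. This proves both the invertibility and \eqref{winding}.
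\end{proof}

\begin{cor}\label{parallel}
Theorem~\ref{B} holds.
\end{cor}
\begin{proof}
All the $a_i$ equal $a$, so $I=\Z$ and no index is close. Take a strict pivot system for $(x_i)$. For $n>0$, strictness gives $v(x_{i-n})>2T_{i-n}\geq\sigma_i$, and \eqref{two} gives $n+v(x_{i+n})\geq n+\sigma_{i+n}>\sigma_i$. So $v(C^{-1}g_{i,0}-x_i)>\sigma_i$ by Lemma~\ref{unit}. Lemma~\ref{tail}, with the gauge $B_i=\sigma_i+v(C)$, gives $v(C^{-1}g_{i+1,a})\geq\sigma_{i+1}+2>\sigma_i$. Hence $v(C^{-1}y_i-x_i)>\sigma_i$.

It follows that $T_i+v(C)/2$ defines a strict pivot system for $(y_i)$ with the same set $S$, and that $y_i/(Cx_i)$ reduces to $1$ for $i\in S$. Now apply Corollary~\ref{main}.
\end{proof}

\end{document}
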